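# First-passage percolation on the hypercube: limit laws for the passage time, the covering time and the diameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** Give the edges of the undirected $n$-cube independent exponential weights. We determine the limit law of the passage time between antipodal vertices, and between any two vertices at macroscopic distance. The near-optimal paths form a Cox process in the limit, and the length of the geodesic obeys a central limit theorem. We then find the limits of the covering time of Richardson's model ($\approx1.435$) and of the weighted diameter ($\approx2.128$), and prove limit laws for both.

## 1. Introduction

Let $Q_n=\{0,1\}^n$, with addition mod 2, Hamming weight $|v|$ and distance $d(u,v)=|u+v|$. The edges carry independent mean-one exponential weights $\xi_e$. A *path* is a self-avoiding walk. A path $\pi$ has $|\pi|$ edges and total weight $X_\pi$, and $T(u,v)$ is the least weight of a path from $u$ to $v$. Put
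$$T_n=T(0,\mathbf 1),\qquad \mathrm{Cov}_n=\max_vT(0,v),\qquad \mathrm{Diam}_n=\max_{u,v}T(u,v).$$

### Previous results

Fill and Pemantle [FP], with an argument of Durrett, showed that $T_n$ lies asymptotically between $\log(1+\sqrt2)$ and $1$. Martinsson [M1] proved that $\|T_n-\log(1+\sqrt2)\|_p=\Theta(1/n)$ for all $1\le p<\infty$, and found the length of the geodesic to first order. In [M2] he found $T(0,v)$ to first order for all $v$.

Kistler and Schertzer [KS] described the geometry of near-optimal paths. They left open the "issue of fluctuations and weak limits", and suggested a central limit theorem for the length. A limit law was known only for *oriented* paths, by Kistler, Schertzer and Schmidt [KSS].

For the covering time and the diameter, to our knowledge, even the first order was unknown. The best asymptotic bounds were $\mathrm{Cov}_n\ge1.414$ [FP], and $\mathrm{Cov}_n\le1.575$ and $\mathrm{Diam}_n\le2.268$ (Bollobás and Kohayakawa [BK], combined with [M1]).

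The recent mean-field limit theorems of [DK] require degrees polynomial in the number of vertices, which excludes $Q_n$. The cover time results of [Z] concern branching random walks.

### The limit objects

For $x\in(0,1]$ let $\theta=\vartheta(x)$ solve $(\sinh\theta)^x(\cosh\theta)^{1-x}=1$. With $\vartheta(0)=0$, the function $\vartheta$ is continuous and increasing on $[0,1]$, and smooth on $(0,1]$. Set
$$\lambda=x\coth\theta+(1-x)\tanh\theta,\qquad \kappa=e^{-\theta-\theta/\lambda},$$
$$\sigma^2=\lambda\theta+\theta^2\big(1-x\coth^2\theta-(1-x)\tanh^2\theta\big).$$

Let $\mathcal T$ be the rooted tree in which the lengths $l_e$ of the edges from each vertex to its children form an independent rate-one Poisson process on $(0,\infty)$. Label the edges independently, with $\omega_e=\coth\theta$ with probability $x$ and $\omega_e=\tanh\theta$ otherwise. Then
$$W_r=\sum_{\alpha}\prod_{e\in\alpha}\omega_ee^{-\lambda l_e},$$
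summed over the paths $\alpha$ of $r$ edges from the root, is a mean-one martingale. Its limit $W$ is almost surely positive (Lemma 3.2). Let $W'$ be an independent copy of $W$.

Let $S$ be the shortest edge length at the root, and put $\widetilde W=e^{\lambda S}W$. Then $S$ is standard exponential and independent of $\widetilde W$.

### New results

**Theorem 1.** Let $v=v_n$ satisfy $x_n=|v|/n\to x\in(0,1]$, and let $\theta_n,\lambda_n$ be the values of $\theta,\lambda$ at $x_n$. On $(-\infty,y_0]\times\mathbb R$, for every $y_0$, the point process
$$\sum_{\text{paths }\pi:0\to v}\delta_{\left(n(X_\pi-\theta_n),\ (|\pi|-n\lambda_n\theta_n)/\sqrt n\right)}$$
converges in distribution to the Cox process with intensity $\kappa WW'\,\lambda e^{\lambda y}dy\otimes N(0,\sigma^2)$.

**Corollary 2.** Let $x=1$, so that $\theta=\log(1+\sqrt2)$ and $\lambda=\sqrt2$. Let $\pi^*$ be the geodesic from $0$ to $\mathbf 1$.

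(a) For every $y$,
$$\mathbb P\big(n(T_n-\theta)>y\big)\to\mathbb E\exp\big(-e^{-\theta(1+1/\sqrt2)}\,WW'e^{\sqrt2y}\big),$$
and all moments of $n(T_n-\theta)$ converge.

(b) $(|\pi^*|-\sqrt2\theta n)/\sqrt n\Rightarrow N(0,\sqrt2\theta-\theta^2)$, asymptotically independently of $n(T_n-\theta)$.

(c) The law of $\pi^*$ is within total variation distance $o(1)$ of the law $\mathbb S_n(\pi)\propto\theta^{|\pi|}/|\pi|!$ on paths from $0$ to $\mathbf 1$.

(d) For $\beta>\sqrt2$, the ranked Gibbs weights, proportional to $e^{-\beta nX_\pi}$, converge to the Poisson–Dirichlet law $\mathrm{PD}(\sqrt2/\beta,0)$.

In the oriented model the analogue of $W$ is exponential [KSS]. Here it is not: for $x=1$ we have $\mathbb EW_{r+1}^2=1+\mathbb EW_r^2/\sqrt2$, so $\mathbb EW^2=2+\sqrt2$.

Let $H(x)=-x\log x-(1-x)\log(1-x)$ and
$$c_*=\max_{0\le x\le1}\big(\vartheta(x)+H(x)\big)\approx1.435 .$$
The maximizer $x_*\approx0.59$ is unique. With all objects evaluated at $x=x_*$, put
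$$V=\mathbb E[W^{-1/\lambda}\mid\mathcal T],\qquad w_*=\mathbb E\widetilde W^{-1/\lambda},\qquad K_0=\big(1-x_*(1-x_*)\vartheta''(x_*)\big)^{-1/2},$$
$$K_1=K_0\,\kappa^{-1/\lambda}\,\Gamma(1+1/\lambda)\,w_*,\qquad K_2=\tfrac12\big(\log2-H(x_*)\big)w_*K_1 .$$
The conditional expectation in $V$ averages over the labels only. We shall see that all these quantities are finite and positive.

**Theorem 3.** $\ \mathbb P\big(n(\mathrm{Cov}_n-c_*)\le y\big)\to\mathbb E\exp(-K_1Ve^{-y})$ for every $y$.

**Theorem 4.** $\ \mathbb P\big(n(\mathrm{Diam}_n-c_*-\log2)-\log n\le y\big)\to\exp(-K_2e^{-y})$ for every $y$.

### Method

We never count pairs of overlapping paths. If two near-optimal paths share an edge away from the endpoints, one contains a single cheap bypass of the other. A fractional moment bound rules out such bypasses, and this suffices for Poisson approximation.

Conditioning near the endpoints follows [FP, KSS]. The use of random walk bridges and the function $f$ of Section 3 come from [M1, M2]. That extreme distances are produced by vertices whose edges are all heavy is familiar from [FP] and, on the complete graph, from [J2].

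Throughout, "whp" means with probability tending to one, and $c,C$ are positive constants that may change. All limit statements also hold along subsequences of dimensions.

## 2. Walk bridges

In Sections 2 and 3, $v$ is as in Theorem 1. Let $A$ be the adjacency matrix of $Q_n$. By the product structure,
$$m_t(a,b):=e^{tA}(a,b)=\sum_{\text{walks }\pi:a\to b}\frac{t^{|\pi|}}{|\pi|!}=(\sinh t)^{d(a,b)}(\cosh t)^{n-d(a,b)} .$$
Let $\mathbb B_t^{a,b}$ be the probability law on walks from $a$ to $b$ that is proportional to $t^{|\pi|}/|\pi|!$.

The vectors in $\mathbb R_+^\ell$ with sum at most $t$ have volume $t^\ell/\ell!$, and the weights on a path have joint density at most 1. So for any set $\mathcal A$ of paths from $a$ to $b$,
$$\mathbb E\#\{\pi\in\mathcal A:X_\pi\le t\}\le m_t(a,b)\,\mathbb B_t^{a,b}(\mathcal A).\tag{2.1}$$
If $d(a,b)=|v|+O(1)$ and $y=O(1)$, then
$$m_{\theta_n+y/n}(a,b)=(1+o(1))\,e^{\lambda y}(\tanh\theta)^{d(a,b)-|v|}.\tag{2.2}$$

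Encode a walk $\pi_0,\dots,\pi_\ell$ by its word of directions, with letters in $\{1,\dots,n\}$. Under $\mathbb B_t^{a,b}$ the letter counts $N_i$ are independent. Each is Poisson$(t)$, conditioned to be odd if $a_i\ne b_i$ and even otherwise. Its mean is $t\coth t$ or $t\tanh t$ respectively, and $\mathbb EN_i(N_i-1)=t^2$ in both cases. Given the counts, the word is uniformly ordered.

A *singleton* is a letter with $N_i=1$. Put $h=\lceil n^{1/5}\rceil$. Call a walk *typical* if the following hold.

- **(T1)** $\ell$ is within $n^{2/3}$ of $n\lambda_n\theta_n$, and $\sum N_i(N_i-1)$ is within $n^{2/3}$ of $n\theta_n^2$. Also $\max N_i\le\log n$, and there are at least $xn/2$ singletons.
- **(T2)** Any $h$ consecutive letters include at most one pair of equal letters, and at least $\log n$ singletons.
- **(T3)** At most $h$ positions carry the same letter as the position two steps later.
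- **(T4)** The first $h$ and last $h$ letters are $2h$ distinct letters.

Since $\lambda\theta\le\theta\coth\theta<1.3$, a typical walk has $\ell<1.5n$. By (T2),
$$d(\pi_i,\pi_j)\ge j-i-2\ \text{ if }j-i\le h,\qquad d(\pi_i,\pi_j)\ge\log n\ \text{ if }j-i\ge h.\tag{2.3}$$
Hence a typical walk is a path exactly when it is *non-backtracking*, meaning that no two consecutive letters are equal.

**Lemma 2.1.** Let $d(a,b)=|v|+O(1)$ and $t=\theta_n+O(1/n)$. Under $\mathbb B^{a,b}_t$:

(a) Whp the walk is typical, and its first $h$ and last $h$ letters avoid any prescribed bounded set of letters.

(b) Given any counts satisfying (T1), the walk is non-backtracking with probability $e^{-\theta/\lambda}+o(1)$, uniformly.

(c) The probability of sharing an edge with a given path of length at most $2n$ is uniformly $o(1)$. So is the probability of meeting a given ball of bounded radius at distance at least $cn$ from $a$ and $b$.

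*Proof.* (a) (T1) follows from Chebyshev's inequality and Poisson tails. Condition on such counts. A given position carries a given letter with probability $O(\log n/n)$, and the same bound holds for two given positions to match. Two distinct pairs of positions both match with probability $O(\log^2n/n^2)$, and there are $O(nh^3)$ such configurations lying within $h$ consecutive positions. Markov's inequality now gives everything except the singleton condition in (T2). That condition follows from the hypergeometric tail bound $e^{-ch}$.

(b) Distinguish the occurrences of each letter, so that the word is a uniform permutation of $\ell$ objects. There are $P=\sum\binom{N_i}2$ pairs of equal objects. Any $k$ disjoint pairs are all adjacent with probability $2^k(\ell-k)!/\ell!$, and for $k$ distinct overlapping pairs the probability is no larger. Since $\max N_i\le\log n$, almost all $k$-tuples of pairs are disjoint. So the number of adjacent equal pairs has $k$th factorial moment asymptotic to $(2P/\ell)^k\to(\theta/\lambda)^k$, and it is asymptotically Poisson.

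(c) Fix $q$, and let $z$ have distance at least $q$ from $a$ and from $b$. We claim that
$$\mathbb B_t^{a,b}(\text{typical and visits }z)=O(n^{-3q/4}).\tag{2.4}$$
Condition on the counts, and let $\Sigma$ be the set of singletons. At a visit to $z$, the singletons already used form the set $\Sigma'=\Sigma\cap\operatorname{supp}(z+a)$. There are three cases.

- If $q\le|\Sigma'|\le|\Sigma|-q$, these singletons come first with probability $1/\binom{|\Sigma|}{|\Sigma'|}=O(n^{-q})$.
- If $|\Sigma'|<q$, then by (T2) the visit occurs in the first $h$ steps. So $q$ fixed letters of $\operatorname{supp}(z+a)$ occur there, which has probability $O((h\log n/n)^q)$.
- The remaining case is symmetric to the second.

This proves (2.4). For a ball of radius $r$, take $q=2r+1$ and sum over its $O(n^r)$ vertices. For a path, the first or last edge of the walk lies on it with probability $o(1)$. Every other edge of a typical walk has an endpoint at distance at least 2 from $a$ and $b$, so (2.4) with $q=2$ applies. ∎

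## 3. Near-optimal paths have no bypasses

Fix $y_0$ and let $t=\theta_n+y_0/n$. Call a path $\pi$ from $0$ to $v$ *light* if $X_\pi\le t$. Write $\ell=|\pi|$, and let $t_i$ be the weight of its first $i$ edges.

A path is *off* $\pi$ if it uses no edge of $\pi$. For $i<j$, an *$(i,j)$-bypass* is a path off $\pi$ from $\pi_i$ to $\pi_j$ of weight at most
$$u_{ij}=t_j-t_i+(t-X_\pi).$$

**Proposition 3.1.** The expected number of light paths with any one of the following properties tends to $0$ as $n\to\infty$ and then $r\to\infty$.

(a) $\pi$ has an $(i,j)$-bypass with $i+\ell-j\ge r$.

(b) For some $i\ge r$, a path off $\pi$ joins $\pi_i$ to $v'$ with weight at most $t'-t_i$. Here $v'$ is a given vertex with $|v'|/n\to x$ and $d(v,v')\ge cn$, and $t'=\vartheta(|v'|/n)+y_0/n$.

(c) A path off $\pi$ of weight at most $1/2$ joins $\pi$ to $z$. Here $x<1$, and $z$ is a given vertex whose proportion of ones tends to $1/2$ both on $\operatorname{supp}v$ and on its complement.

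The proof uses three lemmas. In this section $u$ and $w$ denote times. Define
$$p(u)=\lambda\sinh u\cosh u-\sinh^2u,\qquad f(u)=\log\cosh u+p(u)\log\tanh u .$$

**Lemma 3.2.** We have $f<0$ on $(0,\theta)$, $f(\theta)=0$ and $f'(\theta)>0$. Moreover $W_r\to W$ in $L^1$, and $W>0$ almost surely.

*Proof.* Put $q=\log\coth u$, so that $\sinh q=1/\sinh2u$ and $\cosh q=\coth2u$. Differentiation gives $f'=\lambda-qp'$ and
$$\tfrac12f''=(q\coth q-1)+\lambda\Big(\cosh q-\frac q{\sinh q}\Big)>0 .$$
Also $f(0+)=0$, and $f(\theta)=0$ because $p(\theta)=x$. Strict convexity gives the first assertions.

Let $a_e=\omega_ee^{-\lambda l_e}$ for the edges at the root, so that $\mathbb E\sum a_e=1$. Biggins' theorem [B, L] gives $L^1$ convergence provided $\mathbb E\sum a_e\log a_e$ is finite and negative and $\mathbb EW_1\log^+W_1<\infty$. Here $\mathbb EW_1^2<\infty$. Since $p'(\theta)=x\coth\theta-(1-x)\tanh\theta$,
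$$\mathbb E\sum a_e\log a_e=\frac{\mathbb E[\omega\log\omega]}\lambda-1=-\frac{f'(\theta)}\lambda<0 .$$
So $\mathbb P(W=0)<1$. If $W=0$, then infinitely many independent copies of $W$ vanish, one for each child of the root. Hence $\mathbb P(W=0)=0$. ∎

**Lemma 3.3.** There is $\gamma\in(0,1)$, depending only on $x$, such that for large $n$ and $0<u\le t$,
$$D(u):=\sum_zm_{t-u}(0,z)\,m_u(z,v)^{1+\gamma}\le Ce^{-cn\min(u,\,t-u)} .$$

*Proof.* The sum factorizes over coordinates. This gives $D(u)=m_t(0,v)e^{nF}$, where
$$F=\gamma\log\cosh u+x_n\log(1-p_1+p_1\tanh^\gamma u)+(1-x_n)\log(1-p_0+p_0\tanh^\gamma u),$$
$$p_1=\frac{\sinh u\cosh(t-u)}{\sinh t},\qquad p_0=\frac{\sinh u\sinh(t-u)}{\cosh t}.$$
By (2.2), $m_t(0,v)=O(1)$. Put $\delta=\min(x/4,\theta/2)$.

For $u\le\delta$ we have $p_1\ge u/2$ and $1-\tanh^\gamma u\ge1-e^{-\gamma}\ge\gamma/2$. So, for every $\gamma\in(0,1)$,
$$F\le\gamma(u^2/2-x_nu/4)\le-\gamma xu/10 .$$

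For $u\ge\delta$, let $\Lambda=x_n\log\sinh t+(1-x_n)\log\cosh t$, which is $O(1/n)$. As a function of $(\gamma,u,t,x_n)$, the difference $F-\gamma\Lambda$ is smooth and vanishes when $\gamma=0$ or $u=t$. It therefore equals $\gamma(t-u)G$ with $G$ continuous.

At $t=\theta$ and $x_n=x$ we have $xp_1+(1-x)p_0=p(u)$. So at $(\gamma,t,x_n)=(0,\theta,x)$ we get $G=f(u)/(\theta-u)$, with value $-f'(\theta)$ at $u=\theta$. By Lemma 3.2 this is negative on $[\delta,\theta]$. By compactness, $G\le-c$ on $[\delta,t]$ for small $\gamma$ and large $n$. ∎

Put $u_0=n^{-9/10}$, $g_u(z)=m_u(z,v)^{1+\gamma}$ and
$$I_r(v)=\sum_{k\ge r}(k+1)\int_0^{t-u_0}\frac{w^{k-1}}{(k-1)!}\,(A^kg_{t-w})(0)\,dw .$$

**Lemma 3.4.** $\lim_{r\to\infty}\limsup_nI_r(v)=0$.

*Proof.* Moving one step changes $m_u(\cdot,v)$ by a factor of at most $\coth u$. Hence $Ag_u\le n\coth^2(u)\,g_u$. So for fixed $K$, the range $w\le K/n$ contributes at most $C\sum_{k\ge r}(k+1)(CK)^k/k!$, which tends to $0$ as $r\to\infty$.

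For $w>K/n$, use
$$\sum_{k\ge1}(k+1)\frac{w^{k-1}}{(k-1)!}A^k=e^{wA}(2A+wA^2).$$
With $u=t-w$, the summed integrand is at most $(2n\coth^2u+wn^2\coth^4u)D(u)$. By Lemma 3.3 this is at most $Cn(1+nw)e^{-cnw}$ if $w\le t/2$, and at most $Cn^6e^{-cn^{1/10}}$ otherwise. The integral is therefore at most $C\int_K^\infty(1+s)e^{-cs}ds+o(1)$. Let $K\to\infty$. ∎

*Proof of Proposition 3.1.* Given the weights on $\pi$, the other weights are still independent exponentials. By (2.1), a path off $\pi$ from $a$ to $b$ of weight at most $u$ then exists with probability at most
$$\min(1,m_u(a,b))\le m_u(a,b)^\gamma .$$

**(a), when $u_{ij}\ge u_0$.** Cut $\pi$ at $i$ and $j$. Suppose the two outer pieces together have $k$ edges, weight $w$ and displacement $z=\pi_i+\pi_j+v$. There are $(k+1)A^k(0,z)$ such pairs of walks, and their weights contribute volume $w^{k-1}dw/(k-1)!$.

Since $u_{ij}=t-w$, the inner piece contributes at most $m_{t-w}(\pi_i,\pi_j)=m_{t-w}(z,v)$. The bypass contributes at most $m_{t-w}(z,v)^\gamma$. The total is at most $I_r(v)$.

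**(a), when $u_{ij}<u_0$.** By (2.1) and Lemma 2.1 we may discard atypical paths. We may also discard paths on which some $h$ consecutive weights sum to less than $u_0$. Indeed, for a typical walk such weight vectors have volume at most
$$\ell\,\frac{u_0^h}{h!}\,\frac{t^{\ell-h}}{(\ell-h)!}\le\ell\Big(\frac{e\ell u_0}{ht}\Big)^h\frac{t^\ell}{\ell!}=o(1)\frac{t^\ell}{\ell!}.$$
So $j-i<h$, which leaves at most $2nh$ pairs $(i,j)$.

By (2.3), a one-edge bypass requires $j-i=3$, with the first and third letters equal. By (T3), one exists with probability at most $hu_0\to0$.

For any two distinct vertices, the walks with at least two edges contribute $O(nu_0^3+u_0^2)$ to $m_{u_0}$. So a longer bypass exists with probability $O(n^2hu_0^3)=O(n^{-1/2})$.

**(b)** Cutting at $i$ bounds the expectation by
$$\sum_{k\ge r}\int_0^{\min(t,t')}\frac{w^{k-1}}{(k-1)!}\sum_zA^k(0,z)\,M\min(1,M')\,dw,$$
where $M=m_{t-w}(z,v)$ and $M'=m_{t'-w}(z,v')$.

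Fix a small $\eta>0$. Since $MM'^\gamma\le M^{1+\gamma}+M'^{1+\gamma}$, the range $w\le\theta-\eta$ contributes at most $I_r(v)+I_r(v')$.

For $w>\theta-\eta$ we have $MM'\le(\cosh2\eta)^{2n}(\tanh2\eta)^{d(v,v')}$. The remaining factors sum and integrate to at most $e^{nt}$. The product tends to $0$ if $\eta$ is small enough.

**(c)** The law $\mathbb B_t^{0,v}$ is invariant under coordinate permutations fixing $v$. By Hoeffding's inequality for sampling without replacement, whp the walk has length at most $2n$ and all its vertices are at distance $n/2+o(n)$ from $z$. For such a walk,
$$\sum_im_{1/2}(\pi_i,z)=(\tfrac12\sinh1)^{n/2+o(n)}\to0 .$$
Now apply (2.1). ∎

## 4. The extremal process

### A Poisson approximation

The next lemma is a Laplace transform version of the Chen–Stein coupling bound (compare [BHJ, J1]). Its error terms involve unions of events, so no second moment is needed.

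**Lemma 4.1.** Let finitely many variables $g_i\ge0$ each be a function of a nonempty set of coordinates of a product probability space. Write $i\sim j$ if the two sets meet. Then
$$\Big|\mathbb Ee^{-\sum g_i}-\exp\Big(-\sum\mathbb E(1-e^{-g_i})\Big)\Big|\le b_1+b_2,$$
where
$$b_1=\sum_i\mathbb P(g_i>0)\,\mathbb P(\exists j\sim i:g_j>0),\qquad b_2=\sum_i\mathbb P(g_i>0,\ \exists j\sim i,\ j\ne i:g_j>0).$$

*Proof.* Put $G=\sum g_i$, $G_i=\sum_{j\not\sim i}g_j$, $\Phi(s)=\mathbb Ee^{-sG}$ and $a(s)=\sum\mathbb E[g_ie^{-sg_i}]$. Since $G_i$ is independent of $g_i$,
$$\Phi'+a\Phi=\sum_i\mathbb E\big[g_ie^{-sg_i}(e^{-sG_i}-e^{-s(G-g_i)})\big]-\sum_i\mathbb E[g_ie^{-sg_i}]\,\mathbb E[e^{-sG_i}-e^{-sG}].$$
Because $\int_0^1g_ie^{-sg_i}ds\le\mathbf 1_{g_i>0}$, we get $\int_0^1|\Phi'+a\Phi|\le b_1+b_2$. Now solve this linear equation, using $\Phi(0)=1$ and $a\ge0$. ∎

### The general statement

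Call vectors $z^1,\dots,z^k\in Q_n$ *asymptotically independent*, with given densities, if the empirical law of $(z_i^1,\dots,z_i^k)$, $i\le n$, tends to the corresponding product of Bernoulli laws. We consider a fixed number $J$ of pairs $(u^j,v^j)$ in one of three configurations.

- **(A)** $J=1$, $u^1=0$ and $|v^1|/n\to x\in(0,1]$.
- **(B)** All $u^j=0$, and the $v^j$ are asymptotically independent with density $x\in(0,1)$.
- **(C)** The $2J$ vectors $u^j$ and $u^j+v^j$ are asymptotically independent, with densities $1/2$ and $x\in(0,1)$ respectively.

Put $\theta_n^j=\vartheta(d(u^j,v^j)/n)$.

In case (A) we allow a real *mark* $\chi_n(\pi)$. Fix $r$, and consider $r$-step walks $\alpha:0\to a$ and $\beta:b\to v^1$ whose $2r$ letters are distinct and different from 1 and 2. Let $\pi^\circ$ have law $\mathbb B^{a,b}_{\theta_n}$ conditioned to be non-backtracking. The mark is *admissible with law $\nu$* if $\chi_n(\alpha\pi^\circ\beta)\Rightarrow\nu$ for each $r$, uniformly in $\alpha,\beta$. In cases (B) and (C) the mark is constant.

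**Theorem 4.2.** Let $\psi^j\ge0$ be bounded continuous functions on $\mathbb R^2$ that vanish when the first argument is outside $[-y_0,y_0]$. Put $\Psi^j=\iint(1-e^{-\psi^j})\lambda e^{\lambda y}dy\,d\nu$. Then
$$\mathbb E\exp\Big(-\sum_j\sum_{\pi:u^j\to v^j}\psi^j\big(n(X_\pi-\theta^j_n),\chi_n(\pi)\big)\Big)\to\mathbb E\exp\Big(-\kappa\sum_jW^jW'^j\Psi^j\Big).$$
The $W^j,W'^j$ are independent copies of $W$, except that in case (B) the $W^j$ are built on one common tree $\mathcal T$ with independent labels.

Moreover, whp the geodesic of each pair avoids all the other endpoints.

*Proof.* Call a path for pair $j$ light if its weight is at most $t^j=\theta_n^j+y_0/n$.

**Step 1: truncation.** Fix $r$. Let $U$ be the union of the radius-$r$ balls around the endpoints. Let $\mathcal F$ be generated by the weights of the edges inside $U$.

A path of length $\ell$ is *regular* if $\ell\le2n$ and $\pi_i\notin U$ for $r<i<\ell-r$. Write it as $\alpha\pi^\circ\beta$, where the prefix $\alpha$ and suffix $\beta$ have $r$ edges each. The weights on the *middle* $\pi^\circ$ are independent of $\mathcal F$.

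*Retain* a path if it is regular and all weights on $\alpha$ and $\beta$ are at most $r/n$. By (2.1), (2.3) and Lemma 2.1, the expected number of irregular light paths is $o(1)$. By shifting one weight, the expected number of light paths for pair $j$ with an end weight above $r/n$ is at most
$$2r\,m_{t^j-r/n}(u^j,v^j)\to2re^{\lambda(y_0-r)} .$$
So we may keep only retained paths, at a cost that vanishes as $n\to\infty$ and then $r\to\infty$.

We apply Lemma 4.1 to the retained paths, conditionally on $\mathcal F$. Here $g_\pi$ is the term of $\pi$ in the exponent, and $\pi\sim\pi'$ if their middles share an edge.

**Step 2: the ends.** From each endpoint, explore the outward edges of weight at most $r/n$, to depth $r$. Each explored vertex has $\mathrm{Bin}(n-O(1),1-e^{-r/n})$ children, in uniformly chosen directions. So the total size is tight, and whp all the directions found are distinct and different from 1 and 2.

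For pair $j$, label direction $i$ by $\coth\theta$ if $u_i^j\ne v_i^j$, and by $\tanh\theta$ otherwise. Write $\omega^j(\alpha)$ for the product of the labels along $\alpha$.

With weights multiplied by $n$, the explored trees converge to independent copies of $\mathcal T$, cut at depth $r$ and at edge length $r$. The labels become independent across edges, and in case (B) also across $j$. Hence the sums
$$\sum_\alpha\omega^j(\alpha)e^{-\lambda nX_\alpha},\qquad\sum_\beta\omega^j(\beta)e^{-\lambda nX_\beta}\tag{4.1}$$
converge jointly to $W^j_r$ and $W'^j_r$ with the edges longer than $r$ removed. This removal costs at most $re^{-\lambda r}$ in $L^1$. So these limits tend to $W^j$ and $W'^j$ as $r\to\infty$.

**Step 3: the conditional intensity.** Fix a pair and drop the index $j$. Fix an explored prefix $\alpha$ ending at $a$ and an explored suffix $\beta$ starting at $b$. By (2.2), $m_{\theta_n}(a,b)=\omega(\alpha)\omega(\beta)+o(1)$.

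Whp a bridge from $a$ to $b$ is typical, misses the other balls, and avoids the letters of $\alpha$ and $\beta$ in its first and last $h$ steps. By (2.1), the other bridges contribute $o(1)$. For these good bridges, (T4) and (2.3) show that $\alpha\pi^\circ\beta$ is a regular path exactly when $\pi^\circ$ is non-backtracking.

If $\pi^\circ$ has length $k\sim n\lambda\theta$, then $X_{\pi^\circ}$ is Gamma$(k)$. So, locally uniformly in $y$, the density of $n(X_{\pi^\circ}-\theta_n)$ at $y$ is
$$(1+o(1))\,e^{-\theta}\lambda e^{\lambda y}\,\theta_n^k/k! .$$
Lemma 2.1(b) and admissibility now give
$$\sum_{\pi^\circ}\mathbb E[1-e^{-g_{\alpha\pi^\circ\beta}}\mid\mathcal F]=\kappa\,\omega(\alpha)\omega(\beta)\,e^{-\lambda n(X_\alpha+X_\beta)}\,\Psi+o(1).$$
Summing over $\alpha,\beta$ gives $\kappa\Psi$ times the product of the two sums (4.1), up to an error that tends to $0$ in probability.

**Step 4: the error $b_1$.** Let $N$ be the number of prefix–suffix pairs, which is tight. By (2.1), (2.2) and Lemma 2.1(c), $b_1\le N^2\cdot o(1)$.

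**Step 5: the error $b_2$.** Let $\pi\ne\pi'$ be regular light paths whose middles share an edge. We show that $\pi$ has one of the properties in Proposition 3.1. Then $\mathbb Eb_2\to0$ as $n\to\infty$ and then $r\to\infty$.

Cut $\pi'$ at its visits to vertices of $\pi$. Each piece between consecutive visits, say from $\pi_i$ to $\pi_j$, is either an edge of $\pi$ or a path off $\pi$. Define its *excess* as its weight minus $(t_j-t_i)$. Call it a *forward excursion* if it is off $\pi$ and $i<j$. All other pieces have nonnegative excess.

*Same pair.* The excesses sum to $X_{\pi'}-X_\pi\le t-X_\pi$. There is a forward excursion, namely the piece where $\pi'$ first leaves $\pi$. Since $t-X_\pi\ge0$, some forward excursion has excess at most $t-X_\pi$, so it is an $(i,j)$-bypass.

If $i\le r$ and $j\ge\ell-r$, this bypass would contain the whole middle of $\pi'$. That is impossible, because this middle uses an edge of $\pi$. So property (a) holds.

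*Different pairs, case (B).* Let $\pi$ end at $v$ and $\pi'$ at $v'$. Let $\pi_k$ be the last vertex of $\pi'$ that lies on $\pi$. By regularity of $\pi'$, we have $k>r$.

If $\pi'$ reaches $\pi_k$ with weight at least $t_k$, property (b) holds. Otherwise some forward excursion has negative excess, so it is an $(i,j)$-bypass. Since $\pi'$ avoids the ball around $v$, we have $j<\ell-r$, and property (a) holds.

*Different pairs, case (C).* Here $X_{\pi'}<1$. So the part of $\pi'$ before its first visit to $\pi$, or the part after its last visit, has weight at most $1/2$. After translating the start of $\pi$ to $0$, this is property (c).

Now take expectations in Lemma 4.1, with the error bounded by $\min(1,b_1+b_2)$. Letting $n\to\infty$ and then $r\to\infty$ proves the convergence.

By (2.1) and (2.2), the expected number of paths with $n(X_\pi-\theta_n^j)\le-y$ is at most $e^{-\lambda y}+o(1)$. So the convergence extends to half-lines $(-\infty,y_0]$. Since $W>0$, the rescaled passage times converge jointly, together with the marks of the geodesics. The last assertion follows from this tightness, (2.1) and Lemma 2.1(c). ∎

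### Proofs of Theorem 1 and Corollary 2

The length of a bridge is a sum of independent letter counts. By the central limit theorem and Lemma 2.1(b), the mark $(|\pi|-n\lambda_n\theta_n)/\sqrt n$ is admissible with law $N(0,\sigma^2)$. This proves Theorem 1 and parts (a) and (b) of the corollary. The moments converge by the $L^p$ bounds of [M1] quoted in the introduction.

For (c), let $E_n=\{\pi:\mathbb P(\pi^*=\pi)>\mathbb S_n(\pi)\}$. This set is invariant under coordinate permutations. Pass to a subsequence along which $\mathbb S_n(E_n)\to s$.

By symmetry and (T4), conditioning $\mathbb B_\theta^{0,\mathbf 1}$ on a given prefix and suffix with $2r$ distinct letters changes the probability of any invariant event by $o(1)$. Under this conditioning, a middle of length $k$ has weight proportional to $\theta^k/(k+2r)!$. Since $k/n$ concentrates at $\sqrt2\theta$, this law is within total variation $o(1)$ of $\mathbb B_\theta^{a,b}$.

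Together with Lemma 2.1(b), this shows that $\mathbf 1_{E_n}$ is admissible with law Bernoulli$(s)$. So $\mathbb P(\pi^*\in E_n)\to s$, which proves (c).

For (d), the images $e^{-\beta y}$ of the limit points form, given $WW'$, a Poisson process with intensity proportional to $z^{-1-\sqrt2/\beta}dz$. Its normalized ranked points have law $\mathrm{PD}(\sqrt2/\beta,0)$. By concavity of $\log\sinh$, we have $m_{\theta+y/n}(0,\mathbf 1)\le e^{\sqrt2y}$. So the paths above level $y_0$ contribute $O(e^{-(\beta-\sqrt2)y_0})$ in expectation to $\sum_\pi e^{-\beta n(X_\pi-\theta)}$, uniformly in $n$. ∎

## 5. Upper tails

To take maxima over exponentially many vertices, we need tail bounds that are sharp up to constants over the whole large deviation range. We obtain them from many disjoint copies of the following subgraph.

**Lemma 5.1.** For $\delta,\eta>0$ there is $K$ such that the following holds for large $n$. If $|v|\ge\delta n$ and $v_1=v_2=1$, then with probability at least $1-\eta$ there is a path from $0$ to $v$ inside $\{z:z_1\ge z_2\}$ of weight at most $\vartheta(|v|/n)+K/n$.

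*Proof.* Otherwise there is a sequence of counterexamples with $n,K\to\infty$ and $|v|/n\to x\ge\delta$. Give a walk the mark 1 if letters 1 and 2 each occur exactly once, in that order, and the mark 0 otherwise. Paths with mark 1 stay in $\{z_1\ge z_2\}$.

By Lemma 2.1(b) and symmetry, this mark is admissible with $\nu(1)=\frac12(\theta/\sinh\theta)^2>0$. The limit process therefore almost surely has points with mark 1, a contradiction. ∎

Let $\mu_u$ be the least weight of an edge at $u$, so that $n\mu_u$ is standard exponential. For a fixed integer $R\ge2$, let $\tau_u$ be the first time $s$ at which $\{z:T(u,z)\le s\}$ has $R$ vertices. It depends only on edges within distance $R$ of $u$.

By memorylessness, $\tau_u-\mu_u$ is independent of $\mu_u$. It is dominated by a sum of $R$ independent exponentials of rate $2n-2$. Hence, for large $n$,
$$\mathbb Ee^{\frac74n(\tau_u-\mu_u)}\le C_R,\qquad\mathbb P(\tau_u>s)\le C_Re^{-ns}.\tag{5.1}$$

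Call a pair $u,v$ *$\delta$-central* if $\delta\le d(u,v)/n\le1-\delta$. Write $\vartheta_{uv}=\vartheta(d(u,v)/n)$.

**Proposition 5.2.** For $\delta,\varepsilon>0$ there are $R,C$ such that, for large $n$, all $\delta$-central pairs and all $0\le y\le3n$,
$$\mathbb P\big(n(T(u,v)-\tau_u-\tau_v-\vartheta_{uv})>\varepsilon y+C\big)\le5e^{-2y}.$$

*Proof.* Take $u=0$. Let $L_0$ be the Lipschitz constant of $\vartheta$ on $[\delta/2,1]$. Put
$$\rho=\min\Big(\frac\delta{40},\frac\varepsilon{2+4L_0}\Big),\qquad M=\lfloor\rho y\rfloor+1\le\frac{\delta n}{12}.$$

Grow the clusters $\mathcal C_0$ and $\mathcal C_v$ around $0$ and $v$ until times $\tau_0$ and $\tau_v$. Given this growth, the residual weights of their boundary edges and the weights of all untouched edges are independent standard exponentials. Choose disjoint sets $I_0,I_v$, each of at least $\delta n/3$ coordinates that vanish on $\mathcal C_0\cup\mathcal C_v$.

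For $i\in I_0$, the least residual weight of an edge leaving $\mathcal C_0$ in direction $i$ is exponential with rate $R$. Choose the $M$ best directions $i_1,\dots,i_M$. The largest of their residual weights is a sum of $M$ independent exponentials with rates at least $R\delta n/4$. If $R$ is large, it exceeds $\rho y/n$ with probability at most
$$2^Me^{-R\delta\rho y/8}\le2e^{-2y}.$$
Choose directions $i'_1,\dots,i'_M\in I_v$ leaving $\mathcal C_v$ in the same way.

Let $I$ be the set of the $2M$ chosen directions. With $e_i$ the unit vectors, put
$$\mathcal H_k=\big\{z:\ z|_I\in\{e_{i_k},\ e_{i_k}+e_{i'_k},\ e_{i'_k}\}\big\},\qquad k\le M .$$
These sets are disjoint and miss both clusters. So their internal weights are still independent standard exponentials.

The set $\mathcal H_k$ contains the outer ends of the $k$th chosen edges at $\mathcal C_0$ and at $\mathcal C_v$. With these two ends, it is a copy of the configuration of Lemma 5.1 in dimension $n'=n-2M+2$. The distance $d'$ between the ends satisfies $|d'-|v||\le2R$, so
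$$\vartheta(d'/n')\le\vartheta_{0v}+4L_0(R+M)/n .$$

Apply Lemma 5.1 with $\delta/2$ and $\eta=e^{-2/\rho}$. All $M$ crossings fail with probability at most $\eta^M\le e^{-2y}$. Outside the three exceptional events,
$$n(T(0,v)-\tau_0-\tau_v-\vartheta_{0v})\le2\rho y+4L_0(R+M)+2K\le\varepsilon y+C.\qquad∎$$

For $d(u,v)\ge2$ define
$$\widetilde Y_{uv}=n\big(T(u,v)-\mu_u-\mu_v-\vartheta_{uv}\big).$$
Every path from $u$ to $v$ uses exactly one edge at each endpoint. So by memorylessness, $\widetilde Y_{uv}$, $\mu_u$ and $\mu_v$ are independent. Proposition 5.2 with $\varepsilon=1/7$, together with (5.1), gives for $\delta$-central pairs
$$\mathbb P(\widetilde Y_{uv}>y)\le Ce^{-3y/2},\qquad0\le y\le3n.\tag{5.2}$$

Now let $d(u,v)/n\to x\in(0,1)$, and let $\mathcal E$ be an independent standard exponential. By Theorem 1,
$$n(T(u,v)-\vartheta_{uv})\Rightarrow\frac1\lambda\log\frac{\mathcal E}{\kappa WW'}=\widetilde Y+S+S',\qquad\widetilde Y:=\frac1\lambda\log\frac{\mathcal E}{\kappa\widetilde W\widetilde W'}.\tag{5.3}$$
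The three summands are independent, and the characteristic function of $S+S'$ has no zeros. Dividing by it gives $\widetilde Y_{uv}\Rightarrow\widetilde Y$. By (5.2),
$$\mathbb Ee^{\widetilde Y}=\kappa^{-1/\lambda}\,\Gamma(1+1/\lambda)\,\big(\mathbb E\widetilde W^{-1/\lambda}\big)^2<\infty.\tag{5.4}$$

**Lemma 5.3.** For small enough $\delta$, whp every pair that is not $\delta$-central has $T(u,v)\le1.8$, and every such pair with $u=0$ has $T(0,v)\le1.2$.

*Proof.* Apply Proposition 5.2 with $\varepsilon=0.01$ and $y=n$. Since $4^ne^{-2n}\to0$, whp all central pairs satisfy $T(u,v)\le\vartheta_{uv}+\tau_u+\tau_v+0.02$.

For a non-central pair, form $z$ by flipping $\lceil\delta n\rceil$ coordinates of $v$. Choose them where $u$ and $v$ agree if $d(u,v)<\delta n$, and where they differ otherwise. Then $(u,z)$ and $(z,v)$ are central.

There are exponentially many choices of $z$, and hence exponentially many with independent $\tau_z$. So whp every non-central pair has a choice with $\tau_z\le0.01$. For small $\delta$, the triangle inequality and the continuity of $\vartheta$ give
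$$T(u,v)\le\vartheta_{uv}+\tau_u+\tau_v+0.1 .$$

Take $H(\delta)<0.1$. Each vertex has at most $2e^{nH(\delta)}$ non-central partners. By (5.1) and union bounds, the following hold whp:

- $\tau_v\le0.1$ for all non-central partners $v$ of $0$, including $0$ itself;
- $\tau_u+\tau_v\le\log2+0.1$ for all non-central pairs with $d(u,v)>2R$;
- $\tau_u\le0.8$ for all $u$.

The lemma follows, since $\vartheta_{uv}<0.89$ always and $\vartheta_{uv}=o(1)$ when $d(u,v)\le2R$. ∎

## 6. The covering time

### The variational problem

Write $q=\log\coth\theta$. Implicit differentiation gives $\vartheta'=q/\lambda>0$. So every maximizer of $\vartheta+H$ lies in $(1/2,1)$.

On this interval $\sinh2\theta\ge2$, so $q<1$. Using $\lambda\ge x\coth\theta$, we get
$$\frac{d\lambda}{dx}\ge\frac1{\sinh\theta\cosh\theta}-\frac{x\,\vartheta'}{\sinh^2\theta}\ge\frac{1-q}{\sinh\theta\cosh\theta}>0 .$$
Since $q$ decreases, $\vartheta''<0$ there. So the maximizer $x_*$ is unique and nondegenerate. By (5.4), $w_*<\infty$, and hence $V=e^S\,\mathbb E[\widetilde W^{-1/\lambda}\mid\mathcal T]$ is finite almost surely.

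Put $s_v=c_*-\vartheta(|v|/n)$. Since $1.41<\vartheta(1/2)+\log2\le c_*\le\vartheta(1)+\log2$, we have $0.52<s_v<1.6$. Stirling's formula and Laplace's method give
$$\sum_ve^{-ns_v}\to K_0,\tag{6.1}$$
and the sum concentrates on $|v|/n=x_*+o(1)$.

We need one more estimate. Among $k$ distinct vertices, each has at least $n-k$ edges that touch none of the others. So for $0\le a_i\le2n$,
$$\mathbb P(n\mu_{z_i}\ge a_i\text{ for all }i\le k)\le C_k\,e^{-\sum a_i}.\tag{6.2}$$
If the vertices are pairwise non-adjacent, the $\mu_{z_i}$ are independent.

From now on $x=x_*$. We fix $\delta<1-x_*$ as in Lemma 5.3.

### Proof of Theorem 3

Call $v$ *late* if $T(0,v)>c_*+y/n$. Put $\zeta_v=n(s_v-\mu_v)$. It has density $e^{-ns_v}e^\zeta$ on $\zeta\le ns_v$. If $(0,v)$ is central, then $v$ is late exactly when $\widetilde Y_{0v}>\zeta_v+y-n\mu_0$.

Fix a large $L$. By (5.2) and (6.1), the expected number of central late vertices with $\zeta_v\ge L$, on the event $\{n\mu_0\le L/4\}$, is at most
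$$C\int_L^\infty e^{\zeta}e^{-\frac32(\zeta+y-L/4)}d\zeta=O(e^{-L/8}).$$
Let $N_L$ count the late vertices with $\zeta_v<L$. By Lemma 5.3,
$$\mathbb P(\text{no vertex is late})=\mathbb P(N_L=0)+O(e^{-L/8})+o(1).\tag{6.3}$$

The $J$th factorial moment of $N_L$ is a sum over distinct $v^1,\dots,v^J$. By (6.2), each term is at most $C\prod_je^{-ns_{v^j}}$. If the $v^j$ are sampled independently with probabilities proportional to $e^{-ns_v}$, their empirical law converges in probability to the one required in (B). By bounded convergence it suffices to evaluate the terms in configuration (B).

In that configuration, the event that all $\zeta_{v^j}<L$ has probability $\prod_je^{L-ns_{v^j}}$. By memorylessness, conditioning on it amounts to adding $s_{v^j}-L/n$ to each edge at $v^j$ in an unconditioned environment.

In the unconditioned environment, whp each geodesic avoids the other targets (Theorem 4.2). The addition then increases $T(0,v^j)$ by exactly $s_{v^j}-L/n$. So $v^j$ is late exactly when the unconditioned value of $n(T(0,v^j)-\theta_n^j)$ exceeds $y+L$.

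Let $\varphi(z)=\mathbb Ee^{-zW}$. By Theorem 4.2 and (6.1), the $J$th factorial moment of $N_L$ tends to $\mathbb EZ_L^J$, where
$$Z_L=K_0e^L\,\mathbb E\big[\varphi(\kappa We^{\lambda(y+L)})\mid\mathcal T\big].$$
Since $Z_L$ is bounded, $\mathbb P(N_L=0)\to\mathbb Ee^{-Z_L}$.

Finally, integrating out $S$ gives
$$\varphi(z)=\mathbb P(\mathcal E>ze^{-\lambda S}\widetilde W)=\mathbb E\min\big(1,(\mathcal E/(z\widetilde W))^{1/\lambda}\big).$$
So $z^{1/\lambda}\varphi(z)$ increases to $\Gamma(1+1/\lambda)w_*$ as $z\to\infty$. By monotone convergence, $Z_L\uparrow K_1Ve^{-y}$. Let $L\to\infty$ in (6.3). ∎

## 7. The diameter: proof of Theorem 4

Call an unordered pair *late* if $T(u,v)>c_*+\log2+(\log n+y)/n$. By Lemma 5.3 we need only consider central pairs. Put
$$\Theta_{uv}=n\log2+ns_{u+v}+\log n,\qquad\zeta_{uv}=\Theta_{uv}-n\mu_u-n\mu_v,\qquad B=n\log2+\tfrac12\log n .$$
A pair is late exactly when $\widetilde Y_{uv}>\zeta_{uv}+y$. Whp $n\mu_z\le B$ for every $z$. By (6.1),
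$$\sum_{\{u,v\}}ne^{-\Theta_{uv}}\to K_0/2.\tag{7.1}$$

On the event $\{n\mu_u,n\mu_v\le B\}$, the variable $\zeta_{uv}$ has density $ne^{-\Theta_{uv}}e^\zeta\Delta_{uv}(\zeta)$, where
$$\Delta_{uv}(\zeta)=n^{-1}\min(\Theta_{uv}-\zeta,\ 2B-\Theta_{uv}+\zeta)_+\le1 .$$
If $d(u,v)/n\to x_*$, then $\Delta_{uv}(\zeta)\to\Delta:=\log2-H(x_*)>0$ for each $\zeta$.

Call a central pair a *candidate* if $n\mu_u,n\mu_v\le B$ and $\zeta_{uv}<L$. Let $N_L$ now count the late candidates. By (5.2) and (7.1),
$$\mathbb P(\text{no pair is late})=\mathbb P(N_L=0)+O(e^{-L/2})+o(1).\tag{7.2}$$
We compute the $J$th factorial moment of $N_L$.

**Tuples in which two pairs share a vertex.** By (6.2), the joint law of the integer parts of boundedly many $n\mu_z\le B$ is at most a constant times the product law. So for upper bounds we may treat these variables as independent, after increasing $B$ and $L$ by constants.

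View the $J$ pairs as a graph, and choose a spanning tree of each component. The sum over the first edge of a tree is $O(1)$ by (7.1). Each further vertex $z$, attached to an earlier vertex $u$, must satisfy
$$n\mu_z\ge ns_{u+z}+\tfrac12\log n-O(1).$$
By (6.1), summing over $z$ gives a factor $O(n^{-1/2})$. So these tuples contribute $o(1)$.

**Tuples of disjoint pairs.** By the same comparison, each term is at most $C\prod_jne^{-\Theta_{u^jv^j}}$. As in Section 6, it suffices to evaluate the terms in configuration (C).

Define $\widehat Y_j$ like $\widetilde Y_{u^jv^j}$, but using only paths that avoid the other endpoints. By memorylessness, the vector $(\widehat Y_j)$ is independent of the $2J$ minima $\mu_{u^j},\mu_{v^j}$. By Theorem 4.2 it equals $(\widetilde Y_{u^jv^j})$ whp. Dividing characteristic functions as after (5.3) shows that it converges to $J$ independent copies of $\widetilde Y$.

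If all $J$ pairs are candidates, then all $2J$ minima exceed $1/2$. A path from $u^j$ to $v^j$ through another endpoint then weighs at least $\mu_{u^j}+\mu_{v^j}+1$. So $\widetilde Y_{u^jv^j}=\widehat Y_j$ whenever $\widehat Y_j\le n/10$.

By dominated convergence, the probability that all $J$ pairs are late candidates is therefore
$$\prod_jne^{-\Theta_{u^jv^j}}\cdot\Big[\Big(\Delta\int_{-\infty}^Le^\zeta\,\mathbb P(\widetilde Y>\zeta+y)\,d\zeta\Big)^J+o(1)\Big].$$

By (7.1), $N_L$ converges to a Poisson variable with mean
$$\tfrac12K_0\Delta\int_{-\infty}^Le^\zeta\,\mathbb P(\widetilde Y>\zeta+y)\,d\zeta .$$
As $L\to\infty$, this mean tends to $\frac12K_0\Delta e^{-y}\,\mathbb Ee^{\widetilde Y}$, which equals $K_2e^{-y}$ by (5.4). Now (7.2) completes the proof. ∎
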